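\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\St}{\mathsf S}
\newcommand{\bu}{\overline b}
\newcommand{\bl}{\underline b}

\title[Prevalence of wild initial data]{Prevalence of wild initial data for the Euler equations via convex integration}
\author{Claude}
\date{Autonomous unpublished manuscript}

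\begin{document}

\begin{abstract}
We study the size of the set of wild initial data for the incompressible Euler equations on $\T^n$, that is, data with infinitely many weak solutions obeying the energy inequality. We prove that roughness alone makes a datum wild. It suffices that its $L^2$ distance from the divergence-free fields of Lipschitz constant $\Lambda$ be at least $\Lambda^{-b}$ for all large $\Lambda$, where $(n-2)b<1$. Consequently almost every finite-energy datum, in the sense of prevalence, is wild. So is every vortex sheet in two and three dimensions, and every field with energy spectrum $k^{-\beta}$, where $1<\beta<3$ if $n=2$ and $1<\beta<2$ if $n=3$. The planar threshold is sharp, and the three-dimensional range contains Kolmogorov's spectrum. For Gaussian data with these spectra, the solutions separate with exactly the exponent predicted by Lorenz's theory of predictability.
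\end{abstract}

\maketitle

\section{Introduction}

A turbulent velocity field is widely believed not to determine its own future. In the picture proposed by Lorenz \cite{Lor}, an error at very small scales passes to larger ones in the local eddy turnover time. If the energy spectrum is $k^{-\beta}$ with $1<\beta<3$, these times are summable, so an error of vanishing size reaches finite scales in finite time. Dimensional analysis then gives an error of $L^2$ norm
\begin{equation}\label{lorenz}
t^{(\beta-1)/(3-\beta)}
\end{equation}
at time $t$; see also \cite{LK,PDS}. For an ideal fluid, this suggests non-uniqueness in the Cauchy problem
\begin{equation}\label{euler}
\left\{
\begin{aligned}
&\partial_t u+\Dv(u\otimes u)+\nabla p=0,\\
&\Dv u=0,\qquad u(0)=u^0,
\end{aligned}\right.
\end{equation}
which we consider on $\T^n=\R^n/\Z^n$, $n\ge2$.

Without a condition on the energy, every datum has infinitely many weak solutions \cite{W}. One therefore restricts attention to \emph{admissible} solutions, whose energy never exceeds its initial value. They coincide with the classical solution as long as there is one \cite{BDS,Lions}, and Demmel--Wiedemann \cite{DW} have recently shown that they exist for all data in $L^2$. A datum with infinitely many admissible solutions is called \emph{wild}.

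De Lellis--Sz\'ekelyhidi \cite{DS} found the first wild data, and Sz\'ekelyhidi--Wiedemann \cite{SW} proved that such data are dense in $L^2$. Density persists for H\"older solutions up to Onsager's exponent \cite{DRS}. In these works the datum is produced together with the solutions. Another large class of wild data, in every dimension, was introduced by Cheskidov--Zeng--Zhang \cite{CZZ}. Some prescribed data with special geometry are also known to be wild, such as the flat vortex sheet \cite{Sz}, sufficiently regular planar sheets \cite{MS}, and certain planar power-law vortices \cite{Men}. In the opposite direction, uniqueness holds in two dimensions for a residual set of data in $L^2$; see Galeati \cite{Gal}. Wild data in the plane are thus dense but meagre.

To our knowledge, it has remained open whether wild data are typical or exceptional in the sense of measure, and whether a turbulent spectrum forces a datum to be wild. These are the questions we answer.

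\subsection*{A Perspective from the Cost of a Reynolds Stress}
In their work on the low Mach number limit, Chen--Vasseur--Wang--Yu \cite{CVWY} turn a solution of one fluid system into a subsolution $(v,R)$ of another. They then remove the Reynolds stress $R>0$ by oscillations that are nearly orthogonal to $v$. As a result, the squared $L^2$ size of the correction is controlled by the integral of $\tr R$.

An estimate of this kind enters the last stage of our proof. We read the energy of a subsolution as an exchange rate. Any positive stress may be applied to an ideal fluid, provided the energy $\frac12\int\tr R\,dx$ is set aside while it acts. A stress that works against the strain removes energy from the mean flow, and that energy can pay for a larger stress. The reserve then grows exponentially, at a rate set by the strain. For a Lipschitz flow a zero reserve stays zero, which is weak--strong uniqueness. We show that for a rough flow it need not.

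\subsection*{Strategy and the New Ingredient}
The proof has three stages. First, we lend the fluid a small energy $\eps$ and run the feedback just described. The difficulty is that nothing is known about the flow at positive times, and it might become smooth before it has produced any gain. Our new ingredient is a dichotomy (Lemma \ref{dichotomy}). Either the loan yields a gain $K\eps$ within time $\tau$, or the starting velocity was already close to a field of Lipschitz constant about $K^{(n-2)/2}/\tau$. Indeed, a small gain bounds the time integral of the strongest compression. The vorticity is then small at some time, and Kelvin's theorem carries this information back to the start.

Second, we take such loans on a sequence of time intervals accumulating at $t=0$, and we average the resulting subsolutions. The gain from each interval covers the loan on the next. The average therefore has energy strictly below the initial energy at all positive times.

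Third, we fill this gap by convex integration. We impose the near-orthogonality of \cite{CVWY} at each time, and also between different solutions. This gives
\begin{equation}\label{cost}
\frac34\int_{\T^n}\tr R(t)\,dx\le\|u(t)-v(t)\|_{L^2}^2\le\frac54\int_{\T^n}\tr R(t)\,dx\qquad(t>0),
\end{equation}
and converts the size of the gap into a rate of separation.

Several tools come from \cite{DW}: the averaging of restarted subsolutions, the time-dependent mollifier, and the form of the plane waves. That paper also remarks that non-uniqueness is equivalent to the existence of a subsolution whose mean flow loses energy. Our contribution is to construct such a subsolution from roughness alone.

\subsection*{Main Results}
Let $H$ be the space of divergence-free fields in $L^2(\T^n;\R^n)$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ inner product and norm, $\|\cdot\|_q$ for the $L^q$ norm, and $E(v)=\frac12\|v\|^2$.

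\begin{Definition}\label{def weak}
A bounded, weakly continuous map $u:[0,\infty)\to H$ is a \emph{weak solution} of \eqref{euler} if
\[
(u(t),\varphi)=(u^0,\varphi)+\int_0^t\!\int_{\T^n}u\otimes u:\nabla\varphi\,dx\,ds
\]
for all $t\ge0$ and all smooth $\varphi\in H$. It is \emph{admissible} if $E(u(t))\le E(u^0)$ for all $t\ge 0$. We denote by $\Delta(t)$ the supremum of $\|u(t)-\tilde u(t)\|$ over all pairs of admissible solutions with datum $u^0$.
\end{Definition}

\begin{Definition}\label{def rough}
For $w\in H$ and $\Lambda>1$, let
\[
d(w,\Lambda)=\inf\{\|w-z\|:\ z\in H,\ \|\nabla z\|_\infty\le\Lambda\},
\]
and define two exponents in $[0,\infty]$ by
\[
\bu(w)=\limsup_{\Lambda\to\infty}\frac{-\log d(w,\Lambda)}{\log\Lambda},\qquad
\bl(w)=\liminf_{\Lambda\to\infty}\frac{-\log d(w,\Lambda)}{\log\Lambda}.
\]
We set $\cW=\{w\in H:\ \bu(w)<\frac1{n-2}\}$. For $n=2$ the condition means $\bu(w)<\infty$.
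\end{Definition}

\begin{Theorem}\label{main}
Let $n\ge2$ and $u^0\in H$.
\begin{itemize}
\item[(i)] If $u^0\in\cW$, then $u^0$ is wild. More precisely, for each $a>\bu(u^0)$ there are $c>0$ and weak solutions $u_1,u_2,\ldots\in C([0,\infty);H)$ of \eqref{euler} with constant energy such that
\[
\|u_i(t)-u_j(t)\|\ge c\min\{t,1\}^a\qquad\text{for all }t>0\text{ and }i\ne j.
\]
The same holds with strictly decreasing energy in place of constant energy.
\item[(ii)] If $0<a<\bl(u^0)$, then $\Delta(t)\le t^a$ for all sufficiently small $t$.
\end{itemize}
\end{Theorem}

A Borel subset $A$ of a Banach space $X$ is \emph{prevalent} \cite{HSY} if some compactly supported probability measure gives full measure to every translate of $A$. In finite dimensions this means that the complement of $A$ is Lebesgue null. By the \emph{Gaussian field with spectrum $k^{-\beta}$} we mean
\begin{equation}\label{gauss}
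u^0(x)=\sum_{k\in\Z^n\setminus\{0\}}|k|^{-(\beta+n-1)/2}g_k\,e^{2\pi ik\cdot x},
\end{equation}
where the $g_k$ are standard complex Gaussian vectors orthogonal to $k$, independent apart from the relation $g_{-k}=\overline{g_k}$.

\begin{Theorem}\label{typical}
The set $\cW$ has the following properties.
\begin{itemize}
\item[(i)] It is prevalent in $H$. It is also prevalent among the divergence-free fields in $H^s$ for $0\le s<\frac{n+2}{2(n-1)}$, in $C^\alpha$ for $0<\alpha<\frac1{n-1}$, and, if $n=2$, in $W^{1,p}$ for $1\le p<\infty$.
\item[(ii)] Let $1<\beta<\frac{n+1}{n-1}$. Then $\cW$ contains every $u^0\in H$ with
\[
\liminf_{N\to\infty}N^{\beta-1}\sum_{|k|\ge N}|\widehat{u^0}(k)|^2>0.
\]
The field \eqref{gauss} almost surely belongs to $\cW$ and satisfies
\[
\lim_{t\to0}\frac{\log\Delta(t)}{\log t}=\frac{\beta-1}{3-\beta}.
\]
\item[(iii)] Let $n=2$ or $3$. Then $\cW$ contains every $u^0\in H$ whose set of approximate jump points has positive $\mathcal H^{n-1}$ measure.
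\end{itemize}
\end{Theorem}

\begin{Remark}[On sharpness]
For $n=2$ the thresholds are $s=2$, $\alpha=1$ and $\beta=3$, and none can be raised. Beyond them the data belong to $C^{1,\alpha'}$ for some $\alpha'>0$ (almost surely, in the Gaussian case). A global classical solution then exists and is the only admissible one. For $n=3$ the thresholds are $s=\frac54$, $\alpha=\frac12$ and $\beta=2$, and we do not know whether they are optimal.
\end{Remark}

\begin{Remark}[On the class of solutions]
Our solutions are continuous in time with values in $L^2$. We do not claim that they keep the regularity of the datum, satisfy the local energy inequality, or arise as vanishing viscosity limits.
\end{Remark}

In the plane, then, uniqueness is generic in the sense of category, while non-uniqueness is generic in the sense of measure. Within the class of admissible solutions, Theorem \ref{typical} confirms the exponent \eqref{lorenz} for all $1<\beta<3$ in two dimensions, which is the setting of \cite{Lor}. In three dimensions it covers Kolmogorov's value $\beta=\frac53$, for which $\Delta(t)^2=t^{1+o(1)}$.

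\subsection*{Outline of the Paper}
Section \ref{sec sub} contains the dichotomy (Lemma \ref{dichotomy}) and the construction of a strict subsolution from any datum in $\cW$ (Proposition \ref{strict}). Section \ref{sec ci} gives the convex integration scheme and the estimate \eqref{cost} (Proposition \ref{ci}). In Section \ref{sec pf} we estimate the exponents of Definition \ref{def rough} and prove both theorems.

\section{Construction of subsolutions that lose energy}\label{sec sub}

The goal of this section is a smooth subsolution that attains the datum exactly and has a positive Reynolds stress for all $t>0$. Along the way we allow the stress to be a measure.

\begin{Definition}
A \emph{subsolution from $w\in H$} is a pair $(v,R)$ with the following properties. The map $v:[0,\infty)\to H$ is bounded and weakly continuous. The family $(R_t)_{t>0}$ is a bounded, weak-$*$ measurable family of positive semidefinite symmetric matrix measures on $\T^n$. With $M_t=v(t)\otimes v(t)\,dx+R_t$,
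\begin{equation}\label{sub}
(v(t),\varphi)=(w,\varphi)+\int_0^t\!\int_{\T^n}\nabla\varphi:dM_s\,ds
\end{equation}
for all $t\ge0$ and all smooth $\varphi\in H$. The \emph{energy} of the subsolution is $\cE(t)=\frac12\tr M_t(\T^n)$. The subsolution is \emph{strict} if $v$ and $R$ are smooth and $R>0$ on $(0,\infty)\times\T^n$.
\end{Definition}

Bounds on $\cE$ are understood for almost every time. If $\cE\le e$ on $(0,\infty)$ for a constant $e$, then $E(v(t))\le e$ for every $t$, by weak continuity.

Two operations preserve subsolutions. We may stop one at time $t$ and continue it by any subsolution from $v(t)$. We may also take countable convex combinations of pairs $(v,M)$ that have the same datum and uniformly bounded energies. Indeed, \eqref{sub} and $\cE$ are linear in $(v,M)$, and the condition $M\ge v\otimes v$ is convex.

Let $P_N$ be the orthogonal projection onto the divergence-free trigonometric polynomials with frequencies in $[-N,N]^n$. The first lemma is standard; compare \cite{BDS,DW}.

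\begin{Lemma}\label{basic}
Let $w\in H$ and let $e$ be a constant.
\begin{itemize}
\item[(i)] Suppose that $v_N\in C^1([0,\infty);P_NH)$ and continuous $R_N\ge0$ satisfy $v_N(0)=P_Nw$ and
\[
\partial_tv_N+P_N\Dv(v_N\otimes v_N+R_N)=0,\qquad E(v_N)+\tfrac12\int\tr R_N\,dx\le e.
\]
Then, along a subsequence, $v_N(t)\rightharpoonup v(t)$ for all $t$, where $(v,R)$ is a subsolution from $w$ with $\cE\le e$. In particular, there is a subsolution from $w$ with $\cE\le E(w)$.
\item[(ii)] Let $(v,R)$ be a subsolution with $\cE\le e$, and let $U$ be a smooth solution of the Euler equations on $[0,t]$. Then
\[
Y(s)=E(v(s)-U(s))+e-E(v(s))
\]
is Lipschitz on $[0,t]$, and $|Y'|\le2\|\nabla U\|_\infty Y$ almost everywhere.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) The matrices $M_N=v_N\otimes v_N+R_N$ are bounded in $L^\infty_tL^1_x$. Each Fourier coefficient of $v_N$ is therefore Lipschitz in time, uniformly in $N$. Along a subsequence, $v_N(t)\rightharpoonup v(t)$ locally uniformly in $t$, and $M_N\to M$ weak-$*$. The equation and the bound on the trace pass to the limit, and $M\ge v\otimes v$ by lower semicontinuity. For the last assertion take $R_N=0$, in which case $E(v_N)$ is conserved.

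(ii) We have $Y=e-(v,U)+E(U)$, and $E(U)$ is constant. Testing \eqref{sub} with $U$ and using the equation for $U$ gives
\[
Y'=-\int\nabla U:(v-U)\otimes(v-U)\,dx-\int\nabla U:dR_s .
\]
Since $\|v-U\|^2+\tr R_s(\T^n)\le2Y$, the claim follows.
\end{proof}

We will use two classical facts.
\begin{itemize}
\item[(F1)] For $0<\alpha<1$ there are $c,C>0$, depending only on $n$ and $\alpha$, with the following property. A smooth datum in $H$ of $C^{1,\alpha}$ norm at most $A$ generates a smooth Euler solution on $[-c/A,c/A]$ whose $C^{1,\alpha}$ norm is at most $CA$. See \cite[Chapter 7]{BCD} and \cite[Proposition 3.1]{BDSV}.
\item[(F2)] For $2\le q<\infty$, the operators $\partial_i\partial_j\Delta^{-1}$ have norm at most $C(n)q$ on $L^q(\T^n)$. This follows from Mikhlin's theorem and transference \cite{Gra}.
\end{itemize}
Write $\St f=\frac12(\nabla f+\nabla f^T)$ for the strain of $f$. If $\Dv f=0$, then $\Delta f_j=\partial_i(\partial_if_j\pm\partial_jf_i)$, so (F2) gives
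\begin{equation}\label{korn}
\|\nabla f\|_q\le Cq\|\St f\|_q,\qquad\|\nabla f\|_q\le Cq\|\nabla f-\nabla f^T\|_q .
\end{equation}

\begin{Lemma}\label{short}
Let $0<\kappa<1$ and $B>0$, and let $t>0$ be sufficiently small in terms of $n,\kappa,B$. For every $z\in H$ with $\|\nabla z\|_\infty\le t^{\kappa-1}$ there is a smooth Euler solution $U$ on $[-t,t]$ with
\[
\|U(0)-z\|\le t^B,\qquad\sup_{|s|\le t}\|\nabla U(s)\|_\infty\le1/t .
\]
\end{Lemma}

\begin{proof}
By Galilean invariance we may assume that $z$ has mean zero. Let $U(0)$ be the mollification of $z$ at scale $\ell=t^{B+1}$, and put $\alpha=\kappa/(2B+2)$. Then $\|U(0)-z\|\le t^B$ and
\[
\|U(0)\|_{C^{1,\alpha}}\le C\ell^{-\alpha}t^{\kappa-1}=Ct^{\kappa/2-1}.
\]
Now apply (F1).
\end{proof}

The next lemma is the core of the paper.

\begin{Lemma}[Dichotomy]\label{dichotomy}
There is $C=C(n)$ with the following property. Let $0<\delta\le e^{-2}$, $L=\log(1/\delta)$, $\eps,\tau\in[\delta,1]$ and $K\in[2,1/\delta]$. For every $w\in H$, at least one of the following holds.
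\begin{itemize}
\item[(A)] There is a subsolution from $w$ with $\cE\le E(w)+\eps$ on $(0,\tau)$ and $\cE\le E(w)-K\eps$ on $(\tau,\infty)$.
\item[(B)] There is $z\in H$ with
\[
\|\nabla z\|_\infty\le CL^5K^{(n-2)/2}\tau^{-1},\qquad\|w-z\|^2\le CL^5K^{3n}\eps .
\]
\end{itemize}
\end{Lemma}

\begin{proof}
We argue in four steps. All constants depend only on $n$. Put $q=L^2$ and $q'=q/(q-1)$.

{\bf Step 1.} We define the feedback. For smooth $v\in H$, let $A\ge0$ be the negative part of the symmetric matrix $\St v$, and set
\[
\lambda(v)=\Big(1+\int\tr A^q\,dx\Big)^{1/q},\qquad\Sigma(v)=2n^{-1/q}\lambda^{1-q}A^{q-1}\ge0 .
\]
This is a one-sided eddy viscosity, in the spirit of \cite{Sma}. H\"older's inequality gives $\int\tr A^{q-1}\,dx\le n^{1/q}\lambda^{q-1}$. Hence
\begin{equation}\label{sigma}
\frac12\int\tr\Sigma\,dx\le1,\qquad-\int\Sigma:\nabla v\,dx=2n^{-1/q}(\lambda-\lambda^{1-q})\ge2n^{-1/q}(\lambda-1)\ge 0.
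\end{equation}
Since $\St v$ is trace-free, $|\St v|\le C|A|$, and so $\|\St v\|_q\le C\lambda$.

Consider the following ordinary differential equation for $(v,r)=(v_N,r_N)\in P_NH\times\R$:
\begin{equation}\label{ode}
\left\{
\begin{aligned}
&\partial_tv+P_N\Dv\big(v\otimes v+r\Sigma(v)\big)=0,&&v(0)=P_Nw,\\
&r'=-r\int\Sigma(v):\nabla v\,dx,&&r(0)=\eps .
\end{aligned}\right.
\end{equation}
The vector field is continuous, $r$ is positive and nondecreasing, and $E(v)+r$ is conserved. Peano's theorem thus gives a global solution. By \eqref{sigma}, Lemma \ref{basic}(i) applies with $R_N=r\Sigma(v)$ and $e=E(w)+\eps$.

Suppose that $r_N(\tau)\ge(K+1)\eps$ for infinitely many $N$. Along these $N$ we obtain a subsolution with $\cE\le E(w)+\eps$ whose velocity at time $\tau$ has kinetic energy at most $E(w)-K\eps$. Restarting it at time $\tau$ by Lemma \ref{basic}(i) gives (A).

Otherwise, put $m=\lceil\delta^{-4}\rceil$ and fix $N\ge m$ such that $r_N(\tau)\le2K\eps$ and $\|w-P_Nw\|^2\le\eps$. We drop the index $N$ and prove (B). By \eqref{sigma} and \eqref{ode},
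\begin{equation}\label{lambda}
\int_0^\tau\lambda\,dt\le1+\tfrac12n^{1/q}\log(2K)\le\tfrac12\log K+C,
\end{equation}
where we used $\log K\le L$. In particular, there is a time $t_*\in[0,\tau]$ with
\begin{equation}\label{good}
\lambda(v(t_*))\le CL/\tau .
\end{equation}

{\bf Step 2.} We smooth $v$ in order to control its strain pointwise. Let $\phi$ be the Fej\'er kernel, given by $\widehat\phi(k)=\prod_i(1-|k_i|/m)_+$. Then $\phi\ge0$, $\int\phi\,dx=1$, and
\[
\|\phi\|_{q'}\le m^{n/q}\le1+C/L .
\]
Moreover $(1-\widehat\phi)^2\le1-\widehat\phi^{\,2}\le2|k|^2/m$, so that
\begin{equation}\label{fejer}
\|f-\phi*f\|^2\le\|f\|^2-\|\phi*f\|^2\le m^{-1}\|\nabla f\|^2 .
\end{equation}

Put $V=\phi*v$, and let $\mu(t)\ge0$ be the maximum over $\T^n$ of the largest eigenvalue of $-\St V(t)$. The eigenvalues of $\St V$ sum to zero, so they lie in $[-\mu,(n-1)\mu]$. From $-\St V\le\phi*A$ we get $\mu\le\|\phi\|_{q'}\lambda$. Thus \eqref{lambda} and $\log K\le L$ give
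\begin{equation}\label{mu}
\exp\int_0^\tau\mu\,dt\le CK^{1/2}.
\end{equation}

Since $N\ge m$, the field $V$ solves
\begin{equation}\label{eqV}
\partial_tV+\Dv(V\otimes V+Q)+\nabla p=0,\qquad Q=\phi*(v\otimes v)-V\otimes V+r\,\phi*\Sigma .
\end{equation}
Here $Q\ge0$ by Jensen's inequality. Let $G=E(v)+r-E(V)$. Then $\|Q\|_1\le\int\tr Q\,dx\le2G$. The matrix $Q$ is a trigonometric polynomial with at most $(4m)^n$ modes, so $\|Q\|_\infty\le(4m)^n\|Q\|_1$. By interpolation,
\begin{equation}\label{Qq}
\|Q\|_{q'}\le(4m)^{n/q}\|Q\|_1\le CG .
\end{equation}

As $E(v)+r$ is constant, $G'=-\int Q:\St V\,dx$, and hence $|G'|\le2(n-1)\mu G$. By \eqref{fejer} and \eqref{good},
\[
G(t_*)\le C\delta^4L^2\tau^{-2}+2K\eps\le CK\eps .
\]
Gr\"onwall's inequality and \eqref{mu} yield
\begin{equation}\label{G}
G\le CK^n\eps\qquad\text{on }[0,t_*].
\end{equation}

{\bf Step 3.} We carry the vorticity at time $t_*$ back to time $0$, using the Weber form of Kelvin's theorem (see \cite{Con}). Define
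\[
(\mathcal L\eta)_i=\partial_t\eta_i+V\cdot\nabla\eta_i+\eta_k\,\partial_iV_k .
\]
Let $\eta$ solve the linear transport equation $\mathcal L\eta=0$ on $[0,t_*]$ with $\eta(t_*)=V(t_*)$. Let $\xi$ be the orthogonal projection of $\eta$ onto $H$. Since $\mathcal L\nabla\pi=\nabla(\partial_t\pi+V\cdot\nabla\pi)$ for every function $\pi$, the field $\mathcal L\xi$ is a gradient.

The common vorticity $\Omega_{ij}=\partial_i\eta_j-\partial_j\eta_i$ of $\eta$ and $\xi$ satisfies
\[
(\partial_t+V\cdot\nabla)\Omega_{ij}+\partial_iV_k\,\Omega_{kj}+\partial_jV_k\,\Omega_{ik}=0 .
\]
At a given point, choose an orthonormal basis in which $\St V$ is diagonal, with eigenvalues $\sigma_i$. For $i\ne j$ we have $\sigma_i+\sigma_j=-\sum_{k\ne i,j}\sigma_k\le(n-2)\mu$. Therefore
\[
\tfrac12(\partial_t+V\cdot\nabla)|\Omega|^2=-\sum_{i\ne j}(\sigma_i+\sigma_j)\Omega_{ij}^2\ge-(n-2)\mu|\Omega|^2 .
\]
The flow of $V$ preserves volume, so \eqref{mu} gives
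\[
\|\Omega(t)\|_q\le CK^{(n-2)/2}\|\Omega(t_*)\|_q\qquad(0\le t\le t_*).
\]
By \eqref{korn} and \eqref{good}, $\|\Omega(t_*)\|_q\le2\|\nabla v(t_*)\|_q\le CqL/\tau$. A second use of \eqref{korn} gives
\begin{equation}\label{xi}
\|\nabla\xi(t)\|_q\le CL^5K^{(n-2)/2}\tau^{-1}\qquad(0\le t\le t_*).
\end{equation}

{\bf Step 4.} We show that $\xi(0)$ is close to $w$. Let $\zeta=V-\xi$, so that $\zeta(t_*)=0$. By \eqref{eqV}, the field $\mathcal L\zeta+\Dv Q$ is a gradient. Pairing it with $\zeta$ gives
\[
\frac d{dt}E(\zeta)=-\int\zeta\cdot(\St V)\zeta\,dx+\int Q:(\St V-\St\xi)\,dx .
\]
By \eqref{Qq},
\[
\Big|\frac d{dt}E(\zeta)\Big|\le2(n-1)\mu\,\big(E(\zeta)+G\big)+CG\|\nabla\xi\|_q .
\]
Integrating backward from $t_*$ and using \eqref{mu}, \eqref{G} and \eqref{xi}, we find
\[
E(\zeta(0))\le CK^{n-1}\cdot K^n\eps\cdot\big(L+L^5K^{(n-2)/2}\big)\le CL^5K^{3n}\eps .
\]
By \eqref{fejer} and \eqref{G}, we also have $\|v(0)-V(0)\|^2\le2G(0)\le CK^n\eps$.

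Set $z=\phi*\xi(0)$. Then $\|\nabla z\|_\infty\le\|\phi\|_{q'}\|\nabla\xi(0)\|_q$, and
\[
\|w-z\|\le\|w-v(0)\|+\|v(0)-V(0)\|+\|\phi*(v(0)-\xi(0))\| .
\]
The last term is at most $\|v(0)-V(0)\|+\|\zeta(0)\|$. These estimates give (B).
\end{proof}

For data in $\cW$, alternative (B) can be excluded at every small time.

\begin{Lemma}\label{branch}
Let $u^0\in\cW$ and $E_0=E(u^0)$. Let $a,\gamma>0$ satisfy
\[
(n-2)a<1,\qquad a(1-3n\gamma)>\bu(u^0).
\]
For every sufficiently small $t>0$, with $t'=t^{1-\gamma}$, there is a subsolution from $u^0$ such that
\[
\cE\le
\begin{cases}
E_0&\text{on }(0,t),\\
E_0+t^{2a}&\text{on }(t,t'),\\
E_0-4(t')^{2a}&\text{on }(t',\infty).
\end{cases}
\]
\end{Lemma}

\begin{proof}
Put
\[
\eps=t^{2a},\qquad K=4t^{-2a\gamma},\qquad\tau=t'-t,\qquad\delta=t^{1+2a}.
\]
Then $K\eps=4(t')^{2a}$. For small $t$ we have $\tau\ge t'/2$, and these parameters are allowed in Lemma \ref{dichotomy}.

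Take a subsolution $(v,R)$ from $u^0$ with $\cE\le E_0$, and let $w=v(t)$, so that $E(w)\le E_0$. If $E(w)\le E_0-K\eps$, restart at time $t$ by Lemma \ref{basic}(i). If (A) holds for $w$, continue at time $t$ by the subsolution it provides. In both cases we are done.

It remains to rule out that $E_0-E(w)<K\eps$ and (B) holds. Let $\kappa=\frac\gamma2(1-(n-2)a)>0$. For small $t$, the field $z$ from (B) satisfies
\[
\|\nabla z\|_\infty\le CL^5t^{2\kappa-1}\le t^{\kappa-1}.
\]
Lemma \ref{short} and a time shift give a smooth Euler solution $U$ on $[0,t]$ with $\|U(t)-z\|\le t^a$ and $\|\nabla U\|_\infty\le1/t$. We apply Lemma \ref{basic}(ii) with $e=E_0$, backward in time. This yields
\[
\tfrac12\,d(u^0,1/t)^2\le Y(0)\le CY(t)\le CL^5K^{3n}\eps\le C|\log t|^5\,t^{2a(1-3n\gamma)},
\]
with $C$ independent of $t$. Since $a(1-3n\gamma)>\bu(u^0)$, this is impossible for all sufficiently small $t$.
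\end{proof}

We now let each gain repay the next loan.

\begin{Proposition}\label{strict}
Let $u^0\in\cW$, $E_0=E(u^0)$ and $a>\bu(u^0)$. There is $c>0$ such that the following holds with $\rho(t)=c\,(t/(1+t))^{2a}$. For each of the profiles $e=E_0$ and $e=E_0-\rho/4$, there is a strict subsolution $(\bar v,\bar R)$ from $u^0$ with energy $e$ and
\[
\int_{\T^n}\tr\bar R(t)\,dx\ge\rho(t)/2\qquad\text{for all }t>0.
\]
\end{Proposition}

\begin{proof}
{\bf Step 1.} Choose $a_1\in(\bu(u^0),a)$ with $(n-2)a_1<1$. Then choose $\gamma>0$ so small that Lemma \ref{branch} applies to $(a_1,\gamma)$ and $a_1/(1-\gamma)<a$. Fix a small $t_0>0$, and put $t_j=t_{j-1}^{1/(1-\gamma)}$ for $j\ge1$. Let $(v_j,M_j)$ be the subsolution given by Lemma \ref{branch} for $t=t_j$ and $t'=t_{j-1}$, and form
\[
(v,M)=\sum_{j\ge1}2^{-j}(v_j,M_j).
\]
On $(t_j,t_{j-1})$ only the $j$th subsolution can have energy above $E_0$, and the $(j+1)$st has already made its gain. Hence, on this interval,
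\[
\cE\le E_0+2^{-j}t_j^{2a_1}-2^{-j-1}\cdot4t_j^{2a_1}=E_0-2^{-j}t_{j-1}^{2a_1/(1-\gamma)} .
\]
The $t_j$ decay doubly exponentially, so the subtracted term is at least $c\,t_{j-1}^{2a}$ with $c>0$ independent of $j$. On $(t_0,\infty)$ we have $\cE\le E_0-2t_0^{2a_1}$. After decreasing $c$, we conclude that $\cE\le E_0-\rho$ on $(0,\infty)$.

{\bf Step 2.} We regularize as in \cite[Lemma 3]{DW}, at a scale adapted to $\rho$. Let $\ell(t)=\theta\int_0^t\rho\,ds$, where $\theta>0$ is so small that $\ell'\le1$ and $\theta(E_0+1)\le\frac12$. Let $\chi(\sigma,y)$ be a smooth probability density, compactly supported in $(0,1)\times B_1$ and even in $y$. For a function or measure $f$, which may also depend explicitly on $(\sigma,y)$, write
\[
\langle f\rangle(t,x)=\iint f\big(t+\ell(t)\sigma,\,x+\ell(t)y\big)\chi(\sigma,y)\,d\sigma\,dy .
\]
With $\ell'=\ell'(t)$, define
\[
\bar v=\langle v\rangle,\qquad\widetilde M=\big\langle(1+\ell'\sigma)M-\ell'(y\otimes v+v\otimes y)+(\ell')^2\,y\otimes y\big\rangle .
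\]
Both are smooth for $t>0$, and $\bar v(t)\rightharpoonup u^0$ as $t\to0$. We have
\[
\partial_t\bar v=\big\langle(1+\ell'\sigma)\partial_tv+\ell'\,y\cdot\nabla v\big\rangle,\qquad\Dv(y\otimes v+v\otimes y)=y\cdot\nabla v .
\]
Thus $(\bar v,\widetilde M)$ satisfies \eqref{sub} with datum $u^0$. Since $\langle y\rangle=0$, Jensen's inequality gives
\[
\widetilde M\ge\big\langle(v-\ell'y)\otimes(v-\ell'y)\big\rangle\ge\bar v\otimes\bar v .
\]
The middle term of $\widetilde M$ has zero spatial integral, because $\chi$ is even in $y$. As $\rho$ is increasing,
\[
\widetilde\cE:=\frac12\int\tr\widetilde M\,dx\le(1+\ell')(E_0-\rho)+\frac12(\ell')^2\le E_0-\frac\rho2 .
\]
Hence $e-\widetilde\cE\ge\rho/4$ for either profile, and
\[
\bar R=\widetilde M-\bar v\otimes\bar v+\frac2n(e-\widetilde\cE)\,\mathrm{Id}
\]
has all the required properties.
\end{proof}

\section{Convex integration}\label{sec ci}

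We now convert the stress of a strict subsolution into kinetic energy. The estimates must hold at every time, so we give a complete proof. The waves are those of \cite[Lemma 4]{DW}, and they are placed on a staggered grid as in \cite{DS}.

\begin{Lemma}[$L^2$-coercivity]\label{coercive}
There is $c_0=c_0(n)\in(0,1)$ with the following property. Let $(v,R)$ be a strict subsolution and $I\subset(0,\infty)$ a compact interval. Let $\mathcal F\subset C((0,\infty);L^2)$ be finite, and let $\omega$ be a positive continuous function on $(0,\infty)$. Then there is a strict subsolution $(v+z,R')$ with the same datum and the same energy such that
\begin{align*}
\|z(t)\|^2&\ge c_0\int\tr R(t)\,dx&&\text{for }t\in I,\\
|(z(t),f(t))|&\le\omega(t)&&\text{for }t>0\text{ and }f\in\mathcal F .
\end{align*}
\end{Lemma}

\begin{proof}
{\bf Step 1.} Let $1/h$ be a large even integer, and divide $\T^n$ into the cubes $h(i+(0,1)^n)$, $i\in\Z^n$. Over the cubes with $i_1$ even, use the time intervals $h(l,l+1)$, $l\in\Z$. Over the other cubes, use these intervals shifted by $h/2$.

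Keep the finitely many space-time cells $\mathcal C$ that meet $I\times\T^n$. They are disjoint. For small $h$ they lie in $I'\times\T^n$, where $I'\subset(0,\infty)$ is a fixed compact interval. Choose $\chi_{\mathcal C}\in C_c^\infty(\mathcal C;[0,1])$ equal to $1$ on the concentric closed cell of half the size.

{\bf Step 2.} Let $v_{\mathcal C},R_{\mathcal C}$ be the values of $v,R$ at the center of $\mathcal C$. Write the largest eigenvalue of $R_{\mathcal C}$ as $2\alpha_{\mathcal C}^2$. Let $\mathbf e$ be a corresponding unit eigenvector, and let $\mathbf k\perp\mathbf e$ be a unit vector. Then
\[
R_{\mathcal C}-\alpha_{\mathcal C}^2\,\mathbf e\otimes\mathbf e\ge\tfrac12R_{\mathcal C},\qquad\alpha_{\mathcal C}^2\ge\tfrac1{2n}\tr R_{\mathcal C}.
\]
On $\mathcal C$, put $\vartheta=\mathbf k\cdot(x-tv_{\mathcal C})$ and $\mathcal D=\partial_t+v_{\mathcal C}\cdot\nabla$, and define
\begin{gather*}
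\psi=-N^{-2}\alpha_{\mathcal C}\chi_{\mathcal C}\cos(N\vartheta),\qquad\Phi=\mathbf e\,\partial_{\mathbf k}\psi-\mathbf k\,\partial_{\mathbf e}\psi,\qquad z=\partial_{\mathbf k}\Phi,\\
Z=v_{\mathcal C}\otimes z+z\otimes v_{\mathcal C}-\mathbf k\otimes\mathcal D\Phi-\mathcal D\Phi\otimes\mathbf k .
\end{gather*}
Outside the cells, set $z=0$ and $Z=0$. Since $\Dv\Phi=0$, we have
\[
\Dv z=0,\qquad\Dv Z=v_{\mathcal C}\cdot\nabla z-\mathcal Dz=-\partial_tz .
\]
Also $\int Z\,dx=0$. Adding $(z,Z)$ to $(v,M)$ therefore preserves \eqref{sub}, the datum and the energy.

Because $\partial_{\mathbf e}\vartheta=\mathcal D\vartheta=0$, we have, uniformly as $N\to\infty$,
\[
z=\alpha_{\mathcal C}\chi_{\mathcal C}\cos(N\vartheta)\,\mathbf e+O(N^{-1}),\qquad\mathcal D\Phi=O(N^{-1}).
\]
The new stress on $\mathcal C$ is thus
\[
R'=R-z\otimes z-(v-v_{\mathcal C})\otimes z-z\otimes(v-v_{\mathcal C})+O(N^{-1}).
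\]
On $I'\times\T^n$ the fields $v,R$ are uniformly continuous and $R$ is uniformly positive. Hence $R'>0$ if $h$ is small and then $N$ is large.

{\bf Step 3.} As $N\to\infty$, uniformly in $t$,
\[
\|z(t)\|^2\to\frac12\sum_{\mathcal C}\alpha_{\mathcal C}^2\int\chi_{\mathcal C}^2(t,x)\,dx .
\]
Each $t\in I$ lies in the closed middle half of a time interval from one of the two families. The limit is therefore at least $\frac{2^{-n}}{4n}\sum h^n\tr R_{\mathcal C}$, where the sum runs over the cells with that time interval. As $h\to0$, this sum tends to $\frac12\int\tr R(t)\,dx$, uniformly on $I$. This gives the first estimate with $c_0=2^{-n}/(16n)$.

Finally, $z(t)$ vanishes for $t\notin I'$. It is bounded in $L^2$ and tends to zero in $H^{-1}$ as $N\to\infty$, uniformly in $t$. For $f\in\mathcal F$ the set $f(I')$ is compact in $L^2$, so $(z,f)\to0$ uniformly. Since $\min_{I'}\omega>0$, the second estimate holds for large $N$.
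\end{proof}

Iterating this lemma gives a two-sided version of the estimate of \cite{CVWY}, valid at each time.

\begin{Proposition}\label{ci}
Let $(\bar v,\bar R)$ be a strict subsolution from $u^0$ with energy $e$, and put $g(t)=\int\tr\bar R(t)\,dx$. There are weak solutions $u_1,u_2,\ldots$ of \eqref{euler} such that, for all $t>0$ and $i\ne j$,
\[
E(u_j(t))=e(t),\qquad\tfrac34g(t)\le\|u_j(t)-\bar v(t)\|^2\le\tfrac54g(t),\qquad\|u_i(t)-u_j(t)\|^2\ge g(t).
\]
Each $u_j$ belongs to $C((0,\infty);H)$.
\end{Proposition}

\begin{proof}
Suppose that $u_1,\dots,u_{j-1}$ have been constructed, and let
\[
\mathcal F_0=\{\bar v,\ u_1-\bar v,\ \dots,\ u_{j-1}-\bar v\}.
\]
Start from $(v_1,R_1)=(\bar v,\bar R)$. Given $(v_k,R_k)$, apply Lemma \ref{coercive} with
\[
I=I_k=[1/(k+1),k+1],\qquad\mathcal F=\mathcal F_0\cup\{v_1,\dots,v_k\},\qquad\omega=2^{-k}\min\{1,g/8\},
\]
to obtain $v_{k+1}=v_k+z_k$ and $R_{k+1}$.

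Let $g_k=\int\tr R_k\,dx=2e-\|v_k\|^2$. On $I_k$,
\[
0<g_{k+1}=g_k-\|z_k\|^2-2(z_k,v_k)\le(1-c_0)g_k+2^{1-k}.
\]
Thus $g_k\to0$ locally uniformly on $(0,\infty)$. For $l>k$,
\[
\|v_l-v_k\|^2=g_k-g_l-2\sum_{i=k}^{l-1}(z_i,v_k)\le g_k+2^{2-k}.
\]
So $v_k$ converges locally uniformly to some $u_j\in C((0,\infty);H)$, and $E(u_j)=e$. We also have $\|R_k(t)\|_1\le g_k(t)\le2\sup e$. By dominated convergence in \eqref{sub}, $u_j$ satisfies the identity in Definition \ref{def weak}. That identity shows that $u_j(t)\rightharpoonup u^0$ as $t\to0$, so $u_j$ is a weak solution.

Summing the bounds on $(z_k,f)$ gives the near-orthogonality
\begin{equation}\label{orth}
|(u_j-\bar v,f)|\le g/8\qquad\text{for all }t>0\text{ and }f\in\mathcal F_0 .
\end{equation}
Since $\|u_j-\bar v\|^2=g-2(u_j-\bar v,\bar v)$, the two-sided bound follows. For $i<j$, we use \eqref{orth} with $f=u_i-\bar v$ and obtain
\[
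\|u_i-u_j\|^2\ge\big(\tfrac34+\tfrac34-\tfrac14\big)g\ge g .\qedhere
\]
\end{proof}

\section{The proof of the main results}\label{sec pf}

One more lemma is needed, to estimate the exponents of Definition \ref{def rough}.

\begin{Lemma}\label{exponents}
Let $w\in H$, and let $c$ denote a positive constant.
\begin{itemize}
\item[(i)] Let $0<h<1$. If $\sum_{|k|\ge N}|\widehat w(k)|^2\ge c^2N^{-2h}$ for all large $N$, then $\bu(w)\le\frac h{1-h}$. If $w\in C^h$, then $\bl(w)\ge\frac h{1-h}$.
\item[(ii)] Let $h<1$ and $\sigma\ge0$. Suppose that for every small $\ell$ there are at least $c\ell^{-\sigma}$ disjoint balls $B$ of radius $\ell$ with
\[
\min_{y\in\R^n}\|w-y\|_{L^2(B)}\ge c\ell^{h+n/2}.
\]
Then $\bu(w)\le\frac{h+(n-\sigma)/2}{1-h}$.
\item[(iii)] If $\psi\in H$ and $\bu(\psi)<\infty$, then $\bu(w+s\psi)\le\bu(\psi)$ for almost every $s\in\R$.
\end{itemize}
\end{Lemma}

\begin{proof}
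(i) If $\|\nabla z\|_\infty\le\Lambda$, the part of $z$ with frequencies $|k|\ge N$ has norm at most $\Lambda/N$. Hence $d(w,\Lambda)\ge cN^{-h}-\Lambda/N$, and the choice $N^{1-h}=2\Lambda/c$ proves the first claim. If $w\in C^h$, its mollification at scale $\ell$ has gradient at most $C\ell^{h-1}$ and lies within $C\ell^h$ of $w$. This proves the second claim.

(ii) If $\|\nabla z\|_\infty\le\Lambda$, then $z$ is within $C\Lambda\ell^{1+n/2}$ of a constant in $L^2(B)$. Choose $\ell$ so that $\ell^{h-1}=2C\Lambda/c$. Then $\|w-z\|_{L^2(B)}\ge\frac c2\ell^{h+n/2}$ on each ball. Summing the squares gives $d(w,\Lambda)\ge c'\ell^{h+(n-\sigma)/2}$, which is the claim.

(iii) Let $\bu(\psi)<b<b'$, and choose $\kappa>0$ with $\kappa+(1+\kappa)b<b'$. Put
\[
S_\Lambda=\{s\in\R:\ d(w+s\psi,\Lambda)<\Lambda^{-b'}\}.
\]
Suppose that $s,s'\in S_\Lambda$ and $|s-s'|\ge2\Lambda^{-\kappa}$. Subtracting the two Lipschitz approximations and dividing by $s-s'$ gives
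\[
d(\psi,\Lambda^{1+\kappa})\le\Lambda^{\kappa-b'}<(\Lambda^{1+\kappa})^{-b}.
\]
This is false for large $\Lambda$, so $S_\Lambda$ then has diameter at most $2\Lambda^{-\kappa}$. By the Borel--Cantelli lemma, almost every $s$ belongs to only finitely many of the sets $S_{2^j}$. Since $d$ is nonincreasing in $\Lambda$, such $s$ satisfy $\bu(w+s\psi)\le b'$. Now let $b'$ decrease to $\bu(\psi)$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Apply Proposition \ref{ci} to either subsolution from Proposition \ref{strict}. The resulting solutions have energy $e\le E(u^0)$, which is constant in one case and strictly decreasing in the other. In both cases $e(t)\to E(u^0)$ as $t\to0$. Together with weak continuity, this gives $u_j\in C([0,\infty);H)$. Finally,
\[
\|u_i(t)-u_j(t)\|^2\ge\rho(t)/2\qquad(t>0,\ i\ne j),
\]
which is the required bound.

(ii) Choose $a<a'<\bl(u^0)$ and $\kappa\in(0,1)$ with $(1-\kappa)a'>a$. For small $t$ there is $z\in H$ with
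\[
\|\nabla z\|_\infty\le t^{\kappa-1},\qquad\|u^0-z\|\le t^{(1-\kappa)a'}.
\]
Let $U$ be given by Lemma \ref{short} with $B=a'$. Every admissible solution $u$ is a subsolution with $R=0$ and $\cE\le E(u^0)$. Lemma \ref{basic}(ii) therefore gives
\[
\|u(t)-U(t)\|\le3\|u^0-U(0)\|\le6\,t^{(1-\kappa)a'}.
\]
Hence $\Delta(t)\le12\,t^{(1-\kappa)a'}\le t^a$ for small $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typical}]
(i) The function $d(\cdot,\Lambda)$ is continuous on $H$, and $\bu$ can be computed along $\Lambda=2^j$. So $\cW$ is a Borel set. Each space $X$ in the statement embeds continuously in $H$. It suffices to find one field $\psi\in X\cap\cW$. Indeed, by Lemma \ref{exponents}(iii), the uniform measure on the segment $\{s\psi:0\le s\le1\}$ then gives full measure to every translate of $X\cap\cW$.

For $-n/2<h<1$, let
\[
\psi_h(x)=\chi(|x|)\,|x|^{h-1}(-x_2,x_1,0,\dots,0),
\]
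where $\chi$ is a smooth cutoff equal to $1$ near $0$ and supported in $[0,\frac14]$. This field is divergence-free. Near the origin it is odd and homogeneous of degree $h$. Lemma \ref{exponents}(ii) with $\sigma=0$ gives
\[
\bu(\psi_h)\le\frac{h+n/2}{1-h}.
\]
Thus $\psi_h\in\cW$ whenever $h+\frac n2<\frac{n+2}{2(n-1)}$; for $n=2$ this allows every $h\in(-1,1)$. Moreover, $\psi_h\in H^s$ for $s<h+n/2$, and $\psi_h\in W^{1,p}$ if $(1-h)p<n$. This settles the Sobolev cases, including $H$ itself.

For the H\"older case, take the shear flow
\[
\psi=\Big(\sum_{j\ge1}2^{-j\alpha}\cos(2\pi2^jx_2),\,0,\dots,0\Big)\in C^\alpha .
\]
By Lemma \ref{exponents}(i), $\bu(\psi)\le\frac\alpha{1-\alpha}$. Hence $\psi\in\cW$ when $\alpha<\frac1{n-1}$.

(ii) Put $h=(\beta-1)/2$, so that $0<h<\frac1{n-1}$. The first assertion follows from Lemma \ref{exponents}(i).

For the field \eqref{gauss}, the sum $\sum_{N\le|k|<2N}|\widehat{u^0}(k)|^2$ has mean comparable to $N^{-2h}$ and variance $O(N^{-4h-n})$. By Chebyshev's inequality and the Borel--Cantelli lemma, it is almost surely at least half its mean for all large dyadic $N$. So the lower bound on the spectrum holds almost surely.

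We also have $\mathbb E|u^0(x)-u^0(y)|^2\le C|x-y|^{2h}$. Since the field is Gaussian, Kolmogorov's continuity criterion shows that almost surely $u^0\in C^{h'}$ for all $h'<h$. Lemma \ref{exponents}(i) now gives
\[
\bl(u^0)=\bu(u^0)=\frac h{1-h}=\frac{\beta-1}{3-\beta}\qquad\text{almost surely.}
\]
The two parts of Theorem \ref{main} yield the limit for $\Delta$.

(iii) At an approximate jump point $x$, the rescaled fields $u^0(x+\ell\,\cdot)$ converge in $L^1(B_1)$, as $\ell\to0$, to a field taking two distinct constant values on two half-balls. Hence $x$ belongs, for some $k\ge3$, to the set
\[
J_k=\Big\{x:\ \min_{y\in\R^n}\|u^0-y\|_{L^2(B_\ell(x))}\ge\ell^{n/2}/k\ \text{ for all }0<\ell\le1/k\Big\}.
\]
It follows that $\mathcal H^{n-1}(J_k)>0$ for some $k$.

Take a maximal $2\ell$-separated subset of this $J_k$. The balls of radius $2\ell$ about its points cover $J_k$, so for small $\ell$ it has at least $c\ell^{1-n}$ points. The balls of radius $\ell$ about the same points are disjoint. Lemma \ref{exponents}(ii) with $h=0$ and $\sigma=n-1$ gives $\bu(u^0)\le\frac12$. For $n=2$ or $3$, this shows that $u^0\in\cW$.
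\end{proof}

\begin{thebibliography}{99}

\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, Fourier Analysis and Nonlinear Partial Differential Equations, Springer, 2011.

\bibitem{BDS} Y. Brenier, C. De Lellis, L. Sz\'ekelyhidi Jr., Weak-strong uniqueness for measure-valued solutions, Comm. Math. Phys. 305 (2011), 351--361.

\bibitem{BDSV} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi Jr., V. Vicol, Onsager's conjecture for admissible weak solutions, Comm. Pure Appl. Math. 72 (2019), 229--274.

\bibitem{CVWY} R. M. Chen, A. Vasseur, D. Wang, C. Yu, Universality in the low Mach number limit via a convex integration framework, arXiv preprint, January 2026.

\bibitem{CZZ} A. Cheskidov, Z. Zeng, D. Zhang, Admissible solutions of the Euler equations, arXiv:2610.22491.

\bibitem{Con} P. Constantin, An Eulerian--Lagrangian approach for incompressible fluids: local theory, J. Amer. Math. Soc. 14 (2001), 263--278.

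\bibitem{DRS} S. Daneri, E. Runa, L. Sz\'ekelyhidi Jr., Non-uniqueness for the Euler equations up to Onsager's critical exponent, Ann. PDE 7 (2021), Paper No. 8.

\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, Arch. Ration. Mech. Anal. 195 (2010), 225--260.

\bibitem{DW} J. Demmel, E. Wiedemann, Global existence of admissible weak solutions for the incompressible Euler equations, arXiv:2612.15427.

\bibitem{Gal} L. Galeati, The 2D Euler equations are well-posed for generic initial data in $L^2$, arXiv:2604.14100.

\bibitem{Gra} L. Grafakos, Classical Fourier Analysis, 3rd ed., Springer, 2014.

\bibitem{HSY} B. R. Hunt, T. Sauer, J. A. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, Bull. Amer. Math. Soc. 27 (1992), 217--238.

\bibitem{LK} C. E. Leith, R. H. Kraichnan, Predictability of turbulent flows, J. Atmos. Sci. 29 (1972), 1041--1058.

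\bibitem{Lions} P.-L.Lions, Mathematical Topics in Fluid Mechanics, Vol. 1: Incompressible Models, Oxford University Press, 1996.

\bibitem{Lor} E. N. Lorenz, The predictability of a flow which possesses many scales of motion, Tellus 21 (1969), 289--307.

\bibitem{Men} F. Mengual, Non-uniqueness of admissible solutions for the 2D Euler equation with $L^p$ vortex data, Comm. Math. Phys. 405 (2024).

\bibitem{MS} F. Mengual, L. Sz\'ekelyhidi Jr., Dissipative Euler flows for vortex sheet initial data without distinguished sign, Comm. Pure Appl. Math. 76 (2023), 163--221.

\bibitem{PDS} T. N. Palmer, A. D\"oring, G. Seregin, The real butterfly effect, Nonlinearity 27 (2014), R123--R141.

\bibitem{Sma} J. Smagorinsky, General circulation experiments with the primitive equations. I, Mon. Weather Rev. 91 (1963), 99--164.

\bibitem{Sz} L. Sz\'ekelyhidi Jr., Weak solutions to the incompressible Euler equations with vortex sheet initial data, C. R. Math. Acad. Sci. Paris 349 (2011), 1063--1066.

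\bibitem{SW} L. Sz\'ekelyhidi Jr., E. Wiedemann, Young measures generated by ideal incompressible fluid flows, Arch. Ration. Mech. Anal. 206 (2012), 333--366.

\bibitem{W} E. Wiedemann, Existence of weak solutions for the incompressible Euler equations, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 28 (2011), 727--730.

\end{thebibliography}
\end{document}
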